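# Relating symplectic four-manifolds by a single Stein twist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when one closed symplectic 4-manifold can be turned into another by cutting out Liouville domains and regluing them by contactomorphisms. There are exactly four obstructions: $c_1^2$, $c_2$, $c_1\cdot[\omega]$, and a refinement of the volume which plays the part of Dehn's invariant. When these agree, one regluing is enough, the domain can be taken to be Stein, and the gluing map can be taken to be an involution. For integral forms, the classification which Auroux proposed, and which fails for Luttinger surgery, therefore holds for this wider class of surgeries.

## 1 Introduction

**Theorem 1.1.** *For closed, connected symplectic 4-manifolds $(X,\omega)$ and $(X',\omega')$, the following are equivalent.*

1. *$X'$ is symplectomorphic to the result of removing one connected Stein domain $P$ from $X$ and regluing it by a contact involution of $\partial P$.*
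2. *$X$ and $X'$ are related by a finite sequence of twists.*
3. *$X$ and $X'$ have the same values of $c_1^2$, $c_2$, $c_1\cdot[\omega]$ and $\Delta(\omega)$.*

A *twist* removes a symplectically embedded Liouville domain and puts it back by a contactomorphism of its boundary (Definition 2.1). Luttinger surgery is a twist along $D^*T^2$. The invariant $\Delta(\omega)\in\mathbb R\otimes_{\mathbb Z}\mathbb R$ is the cup square of $[\omega]$ with the coefficients tensored instead of multiplied. Thus, if $[\omega]=\sum v_\alpha h_\alpha$ with $v_\alpha$ real and $h_\alpha$ integral, then
$$\Delta(\omega)=\sum_{\alpha,\beta}(h_\alpha\cdot h_\beta)\,v_\alpha\otimes v_\beta .$$
For a rational class this carries the same information as $[\omega]^2$. In general it carries more (Example 2.4).

**Corollary 1.2.** *Two closed, connected, integral symplectic 4-manifolds with the same $(c_1^2,c_2,c_1\cdot[\omega],[\omega]^2)$ differ by a single twist, by a contact involution, along a Stein domain.*

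Auroux proved that such a pair becomes symplectomorphic after blow-ups and fiber sums [A2]. He asked whether the manifolds themselves are related by Luttinger surgeries [A3, Question 2.6]. The answer is no: Iida [I] and Dai, Hao and Ning [DHN] give counterexamples, using the invariance of Kodaira dimension and of minimality. Corollary 1.2 supplies a surgery for which the answer is yes.

The smooth precedents are the classification of 4-manifolds up to cutting and pasting by Euler characteristic and signature [KKNO], and the cork theorem [CFHS, Ma]. Gay and Kirby [GK] assemble 4-manifolds from a convex and a concave piece with matching open books. They end by asking whether a cork can be reglued compatibly with such a structure. We use their scheme to construct regluings compatible with a symplectic form. Most of the work is on the convex side, where we prove the following.

**Theorem 1.3.** *Let $W$ and $W'$ be connected Stein fillings of the same contact 3-manifold, with the same Euler characteristic and signature. Then the interior of $W$ contains a connected Stein domain $P$, with a contact involution $\tau$ of $\partial P$, such that the twist $W_\tau$ is isomorphic to $W'$ relative to the boundary.*

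Theorem 1.1 has these features:

1. Nothing is assumed about $\pi_1$, $b_2^+$, minimality or rationality. The conclusion is a symplectomorphism, with no stabilization and no deformation.
2. Any two complex surfaces with ample canonical class and equal Chern numbers, with Kähler forms in the canonical class, are one twist apart. This covers any two fake projective planes. Iida's examples show that one twist can change the Kodaira dimension.
3. Every invariant of closed symplectic 4-manifolds which survives twisting is a function of the four listed.
4. The domain has a simple shape. Smoothly, $P$ comes from a plumbing of two families of spheres of square $0$ by surgery on one family, and $\tau$ comes from a symmetry exchanging the families.

The domain depends on the pair $X,X'$, and we obtain no bound on its complexity.

### 1.1 Outline

Section 2 defines twists and checks the four invariants.

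Section 3 uses Lefschetz fibrations to show that $W$ and $W'$ become isomorphic after the same 2-handles are attached to both. The algebra is a variant of that in [A2], which builds on [KK]; the central extension used goes back to [Ge].

Section 4 cancels the effect of these handles on the boundary by adding anti-Lefschetz singularities, which we treat as concave overtwisted ends. The result contains two systems of Lagrangian planes. Surgery on one gives $W$, and surgery on the other gives $W'$. It is a symplectic counterpart of the middle level of the cobordism in [CFHS, Ma]; compare also the surgery on circles in [EF]. We then move the two systems into symmetric position.

Section 5 builds a Weinstein neighborhood with an involution exchanging the systems, and proves Theorem 1.3.

Section 6 finds a common concave piece for $X$ and $X'$. It uses weighted Donaldson divisors [Do], as introduced by Opshtein [Op]. For a smooth divisor, the Stein property of the complement is due to Giroux [G2].

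Section 7 lists some questions.

### 1.2 Notation and conventions

Contact structures are positive and co-oriented, and contactomorphisms preserve co-orientations. We call a Liouville domain *Stein* if it is Liouville homotopic to a Weinstein domain. See [CE] for the equivalence with the complex-analytic notion and for Weinstein handle calculus.

A *filling* of $Y$ is a Liouville domain $W$ together with a contactomorphism $\partial W\to Y$. Its completion is $\widehat W$. Fillings are *isomorphic*, written $\cong$, if their completions are symplectomorphic by a map which is the identity far out on the symplectization of $Y$. A Liouville homotopy fixing the contact structure on the boundary gives an isomorphism.

By moving the boundary inside $\widehat W$, we can make a filling induce any chosen contact form on $Y$, and we do this when gluing. After conjugation by Liouville flows, an isomorphism then becomes a symplectomorphism $W\to W'$ equal to the identity near the boundary.

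## 2 Twists and their invariants

Let $(P,\lambda)$ be a Liouville domain in a symplectic 4-manifold $(X,\omega)$, with $d\lambda=\omega|_P$. The complement in $P$ of the skeleton $\mathrm{Sk}$ is the negative half of the symplectization of $\partial P$. A contactomorphism $\tau$ of $\partial P$ lifts to a map $\hat\tau$ of the symplectization preserving $\lambda$.

**Definition 2.1.** The *twist* $X_\tau$ is the symplectic manifold obtained by gluing a small neighborhood of $\mathrm{Sk}$ to $X\setminus \mathrm{Sk}$ by $\hat\tau$. If $\tau$ preserves $\lambda|_{\partial P}$, this is $(X\setminus \operatorname{int}P)\cup_\tau P$.

**Remark 2.2 (Luttinger surgery).** Give $\partial D^*T^2$ the form $\cos\theta\,dx_1+\sin\theta\,dx_2$. The map $(x,\theta)\mapsto(x+F(\theta),\theta)$ preserves it whenever $F'(\theta)$ is a multiple of $(-\sin\theta,\cos\theta)$. The vector $F(2\pi)-F(0)\in\mathbb Z^2$ is arbitrary, and the resulting twists are the Luttinger surgeries.

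**Proposition 2.3.** *A twist of a closed manifold preserves $c_1^2$, $c_2$, $c_1\cdot[\omega]$ and $\Delta(\omega)$.*

*Proof.* By additivity, $\chi$ and $\sigma$ are preserved, and hence so are $c_2=\chi$ and $c_1^2=2\chi+3\sigma$.

Let $\kappa$ be a cutoff supported in $P$ and equal to $1$ near $\mathrm{Sk}$. The form $\omega-d(\kappa\lambda)$ defines a class $\Omega\in H^2_c(X\setminus\mathrm{Sk};\mathbb R)$. Since $\kappa\lambda$ extends smoothly over both $X$ and $X_\tau$, the symplectic class of each is the image of $\Omega$. Extension by zero respects cup products, for any pairing of coefficient groups. So both $c_1\cdot[\omega]$ and $\Delta(\omega)$ are computed from $\Omega$ inside $X\setminus\mathrm{Sk}$. ∎

**Example 2.4 (A square and a rectangle).** The product of 2-tori of areas $a$ and $b$ has $\Delta=a\otimes b+b\otimes a$. The products with $(a,b)=(1,2)$ and $(\sqrt2,\sqrt2)$ have equal volumes and vanishing Chern classes. But $4(1\otimes1)\ne2(\sqrt2\otimes\sqrt2)$, so no sequence of twists relates them.

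## 3 Stein fillings after adding 2-handles

We use the following known results. A Lefschetz fibration is *allowable* if its vanishing cycles are homologically nontrivial in the fiber.

* **(F1)** Every Stein filling is isomorphic to one supported by an allowable Lefschetz fibration over the disk [LP, AO, GP]. A Weinstein 2-handle attached along a Legendrian curve in a page adds a vanishing cycle. A positive stabilization of the boundary open book is realized by a cancelling pair of Weinstein handles (compare [GK, Lemma 4.1]).
* **(F2)** Two open books supporting a fixed contact structure have positive stabilizations which are isotopic through open books supporting that structure [G1]; see [BHH, LV].
* **(F3)** The contact forms supported by an open book form a contractible space. So do the Liouville structures supported by an allowable Lefschetz fibration [LVW, Theorems A and B].

Let $F$ be a surface of genus at least $4$ with one boundary component. Its mapping class group $\mathrm{Mod}(F)$ is generated by the right-handed Dehn twists $t_c$ about nonseparating curves, and $H_2(\mathrm{Mod}(F);\mathbb Z)\cong\mathbb Z$ [KS].

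Let $\mathcal M$ be the monoid with a generator $x_c$ for each isotopy class of nonseparating curves, and with relations
$$x_cx_d=x_{t_c(d)}x_c .$$
These relations are the Hurwitz moves. A word $w$ has a product $\bar w\in\mathrm{Mod}(F)$, and it defines a Lefschetz fibration over the disk, whose signature we denote by $\sigma(w)$.

**Lemma 3.1.** *If $w,w'\in\mathcal M$ have the same product, length and signature, then $wp=w'p$ for some nonempty word $p$.*

*Proof.* Let $G$ be the group with the same presentation as $\mathcal M$. We first show that $w=w'$ in $G$.

Since $ux_cu^{-1}=x_{\bar u(c)}$, the kernel $K$ of $G\to\mathrm{Mod}(F)$ is central, and all generators are conjugate. Hence $H_1(G)=\mathbb Z$, given by algebraic length. The exact sequence $H_2(\mathrm{Mod}(F))\to K\to H_1(G)$ shows that the subgroup $K_0\subset K$ of elements of length zero is cyclic.

A word representing an element of $K$ defines an achiral Lefschetz fibration over $S^2$ whose fiber is $F$ capped off. Its signature gives a homomorphism $K\to\mathbb Z$ [EN]. By the computations in [EN], the lantern and three-chain relations, embedded with all curves nonseparating, have (length, signature) equal to $(-1,1)$ and $(10,-6)$. These vectors are independent. So the signature is nonzero on the cyclic group $K_0$, and therefore injective on it. The element $ww'^{-1}$ lies in $K_0$, and by Novikov additivity its signature is $\sigma(w)-\sigma(w')=0$. Thus $w=w'$ in $G$.

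Now write $u\approx u'$ if $up=u'p$ in $\mathcal M$ for some $p$. Letting mapping classes act on words letter by letter, we have
$$vu=u\cdot\bar u^{-1}(v).$$
So any two words have a common right multiple, and $\approx$ is transitive. It is clearly compatible with left multiplication. It is compatible with right multiplication because $uv\cdot\bar v^{-1}(p)=upv$.

The quotient $\mathcal M/{\approx}$ is right cancellative by definition. If $vu\approx vu'$, then $\bar u=\bar u'$, so $u\cdot\bar u^{-1}(v)\approx u'\cdot\bar u^{-1}(v)$ and $u\approx u'$. The quotient is therefore also left cancellative, and by Ore's theorem it embeds in a group. The map from $\mathcal M$ to this group factors through $G$. Hence $w\approx w'$, and we may lengthen $p$ to make it nonempty. ∎

**Proposition 3.2.** *Let $W,W'$ be fillings of $Y$ as in Theorem 1.3. There is a nonempty Legendrian link in $Y$ such that the cobordism $H$ formed by attaching Weinstein 2-handles along it satisfies $W\cup H\cong W'\cup H$.*

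*Proof.* By (F1) and (F2), we may assume that $W$ and $W'$ are supported by allowable Lefschetz fibrations inducing the same open book on $Y$. Stabilize both further, until the page has connected boundary and genus at least $4$. The vanishing cycles are then nonseparating. The two monodromy words have the same product and signature. They have the same length because $\chi(W)=\chi(W')$.

Take $p$ from Lemma 3.1, and realize its curves as Legendrian knots on successive pages. This defines $H$. The fibrations on $W\cup H$ and $W'\cup H$ induce the same open book, and their words differ by Hurwitz moves alone. Hence there is a fiber-preserving diffeomorphism between them which is the identity on the boundary.

By (F3), the two Liouville structures are homotopic through supported ones. During the homotopy the boundary contact structure traces a loop of supported structures. This loop is contractible, again by (F3), so Gray's theorem lets us keep the boundary structure fixed. ∎

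## 4 Surgery on Lagrangian planes

### 4.1 The model

Let $S$ be the link of an anti-Lefschetz singularity. That is, $S$ is the 3-sphere with the overtwisted contact structure supported by the annulus open book whose monodromy is a left-handed Dehn twist.

For an explicit form on $S^3\subset\mathbb C^2$, put $s=|z_2|^2$ and $\theta_i=\arg z_i$, and take $a(s)\,d\theta_1+b(s)\,d\theta_2$. Here the curve $(a,b)$ runs from $(1,0)$ to $(0,-1)$ through an angle $3\pi/2$, with $ab'-ba'>0$ and $(a+b)'<0$. The pages are the level sets of $\theta_2-\theta_1$. The core $\Lambda_0=\{\theta_1=\theta_2,\ a+b=0\}$ of a page is Legendrian.

The rotations $r_t(z_1,z_2)=(z_1,e^{\sqrt{-1}\,t}z_2)$ preserve the form. The involution $r=r_\pi$ moves $\Lambda_0$ off itself. Let $\Lambda_1=r_\epsilon(\Lambda_0)$ be a small Legendrian push-off.

Let $N$ be the negative half of the symplectization of $S$, with a thin Weinstein 2-handle attached along $\Lambda_0$. The core of the handle and the cylinder over $\Lambda_0$ form a Lagrangian plane $A_0$, which we orient. Let $N_T$ be the image of $N$ under the backward Liouville flow for time $T$. These sets are arbitrarily small neighborhoods of $A_0$ together with the negative end.

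The handle cancels the monodromy. So $\partial N$ is supported by the annulus open book with trivial monodromy, and $\Lambda_1$ is the core of a page. The same open book bounds
$$Q=D^*S^1\times D^2,$$
whose skeleton is the circle $\gamma=S^1\times\{0\}$. Fix a contactomorphism $\partial N\to\partial Q$ taking $\Lambda_1$ to $S^1\times\{\mathrm{pt}\}$. After moving $\partial Q$ to match the contact forms, the Liouville flows identify
$$N\setminus A_0=Q\setminus\gamma .$$

**Definition 4.1.** A *punctured filling* of $Y$ is a connected exact symplectic 4-manifold $Z$ which, outside a compact set, consists of a positive symplectization end over $Y$ and $n$ negative ends over $S$.

A *system* in $Z$ is a collection $j=(j_1,\dots,j_n)$ of disjoint symplectic embeddings of some $N_T$, such that far down the negative end $j_i$ is a rotation onto the $i$-th end of $Z$. We allow $T$ to be increased at any time. The *planes* of the system are the $j_i(A_0)$. The *surgery* $Z_j$ is obtained by deleting the planes and inserting copies of $\gamma$, using the identification above.

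Since $N_T$ is simply connected, the primitive on $Z$ can be changed by an exact form so as to agree with that of $N$ near the planes and the negative ends. Thus $Z_j$ is the completion of a filling of $Y$.

**Lemma 4.2.** *(a) If a symplectomorphism $g$ of $Z$ is the identity on the positive end and a rotation on each negative end, then $Z_{gj}\cong Z_j$.*

*(b) If $j$ and $j'$ have the same planes and agree on the negative ends, then $Z_j\cong Z_{j'}$.*

*Proof.* Part (a) is immediate. For (b), the germ $\psi=j_i'j_i^{-1}$ preserves the $i$-th plane and is the identity near its end. By Smale's theorem, its restriction to the plane is isotopic to the identity with compact support.

Work in a cotangent neighborhood of the plane. The cotangent lift of this isotopy reduces us to the case where $\psi$ fixes the plane pointwise. Conjugation by fiberwise dilations then joins $\psi$ to the identity through symplectic germs. The whole isotopy is generated by Hamiltonians vanishing on the plane and near its end. Cutting them off gives a compactly supported $g$ with $gj=j'$, and (a) applies. ∎

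### 4.2 Two systems in one manifold

A *symplectic round 1-handle* is the product of $D^*S^1$ with a 2-dimensional Weinstein 1-handle. It is attached along two Legendrian knots [Av]. Two properties follow from the product description.

* **(R1)** A push-off of one attaching knot is Legendrian isotopic, across the handle, to a push-off of the other. The isotopy consists of the circles $S^1\times\{\mathrm{pt}\}$ along one side of the 1-handle.
* **(R2)** If one attaching knot is $S^1\times\{\mathrm{pt}\}\subset\partial Q$, then the round handle cancels $Q$. Indeed, the 2-dimensional 1-handle cancels $D^2$.

**Proposition 4.3.** *For $W,W'$ as in Theorem 1.3, there is a punctured filling $Z$ of $Y$ with two systems $j,j'$ such that $Z_j\cong\widehat W$ and $Z_{j'}\cong\widehat W'$. On the negative ends, $j$ is the identity and $j'$ is $r$.*

*Proof.* Let $K_1,\dots,K_n$ be the link of Proposition 3.2. Form a cobordism $E$ from $Y\times[0,1]$ and $n$ copies of $N$, using round 1-handles to join $K_i$ to the knot $\Lambda_1$ in the $i$-th copy.

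Replacing each $N$ by $Q$ turns $E$ into a trivial cobordism, by (R2). Use this to identify the positive boundary of $E$ with $Y$. Then, for every filling $V$ of $Y$, the copies of $N$ form a system in the completion of $V\cup E$, and surgery on it gives $\widehat V$.

Now build $E$ in another order. Attach the round handles before the 2-handles of the copies of $N$. Since $\Lambda_0$ is a push-off of $\Lambda_1$, (R1) moves the $i$-th 2-handle to a push-off of $K_i$. The 2-handles can then be attached first. So $E$ is homotopic, relative to its negative boundary, to $H\cup E_1$ for some cobordism $E_1$. Proposition 3.2 gives
$$W\cup E\cong (W\cup H)\cup E_1\cong (W'\cup H)\cup E_1\cong W'\cup E,$$
and the composite is the identity on all ends. This provides $Z$ and two systems.

Finally, cut off the Hamiltonian generating $r_t$ on the negative ends, and apply its time-$\pi$ map to the second system. By Lemma 4.2(a), its surgery is unchanged. ∎

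### 4.3 Symmetric position

Write $A_i$ and $B_i$ for the oriented planes of $j$ and $j'$. Adding a point at each negative end of $Z$ turns them into spheres $\bar A_i$ and $\bar B_i$. Put $M_{il}=\bar A_i\cdot\bar B_l$.

**Lemma 4.4 (Slides).** *We can add $\pm1$ times one row of $M$ to another by changing $j$, without changing $j$ on the negative ends or the isomorphism class of $Z_j$.*

*Proof.* Say we want to add $\pm$ row 1 to row 2. Let $Z_1$ be the result of surgery on $j_1$ alone, with new circle $\gamma_1$. Thus $Z_1\setminus\gamma_1=Z\setminus A_1$.

Push a thin finger of $\gamma_1$ along an arc avoiding $A_2,\dots,A_n$, and then once through $A_2$, with whichever sign we choose. The symplectic area swept out is as small as we like. We cancel it at each time by a small wiggle elsewhere on $\gamma_1$. An isotopy of a circle with zero flux extends to a compactly supported Hamiltonian isotopy $g_t$.

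Replace $j_i$ by $g_1^{-1}j_i$ for $i\ge2$. The new planes miss $\gamma_1$, so these embeddings and $j_1$ form a system in $Z$. Its surgery is unchanged, by Lemma 4.2(a) applied in $Z_1$.

The trace of $A_i$ under $g_t^{-1}$ meets $\gamma_1$ once if $i=2$, and not at all if $i>2$. So only the class of $\bar A_2$ changes, and it changes by the linking sphere of $\gamma_1$. This sphere generates $H_2(\partial N)$. With its end filled in, $N$ is $S^2\times D^2$, so the sphere is homologous to $\pm\bar A_1$. ∎

**Lemma 4.5 (Finger moves).** *Suppose the two systems are transverse. For any $i,l$, a compactly supported Hamiltonian isotopy of $j'$ adds exactly two transverse points, of opposite signs, to $A_i\cap B_l$, and changes no other intersection.*

*Proof.* Join $A_i$ to $B_l$ by an arc which otherwise misses all the planes. By the Lagrangian and isotropic neighborhood theorems, we can model a neighborhood of the arc on a neighborhood of the segment $\{x=0,\ y_2=0,\ 0\le y_1\le1\}$ in $T^*\mathbb R^2$. In the model, $A_i$ is the zero section and $B_l$ is the graph of $dx_1$.

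Let $u$ be obtained from $x_1$ by a compactly supported birth of two nondegenerate critical points, with $-\delta<\partial_1u<1+\delta$. Put $u_\epsilon(x)=\epsilon^2u(x_1/\epsilon^2,x_2/\epsilon)$. For small $\delta$ and then small $\epsilon$, the graphs of $d\big((1-t)x_1+tu_\epsilon\big)$ differ from $B_l$ only inside the model. They give the required isotopy. ∎

Let $n^\pm_{il}$ be the numbers of positive and negative points of $A_i\cap B_l$.

**Corollary 4.6.** *In Proposition 4.3 we may assume that the systems are transverse, that every $A_i$ meets every $B_l$, that $n^\pm_{il}=n^\pm_{li}$, and that each $n^+_{ii}$ is even.*

*Proof.* Write $M=u\,e\,v$ with $e$ diagonal and $u,v\in SL_n(\mathbb Z)$. Then $v^Tu^{-1}M=v^Tev$ is symmetric. Elementary matrices generate $SL_n(\mathbb Z)$, so by Lemma 4.4 we may assume that $M$ is symmetric.

Make the systems transverse by a small compactly supported Hamiltonian isotopy. The points added at the ends contribute only to the diagonal of $M$, so $n^+_{il}-n^-_{il}$ is symmetric. Finger moves now give the remaining conditions. ∎

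## 5 The construction of the twist

Assume the conclusion of Corollary 4.6. Let $A=\bigcup A_i$ and $B=\bigcup B_i$, and call the points of $A\cap B$ *crossings*.

**Lemma 5.1.** *The union of $A\cup B$ and the negative ends has a neighborhood $U$, with a primitive $\mu$ of the symplectic form and an involution $\iota$, such that:*

*(a) $\iota^*\mu=\mu$, $\iota(A_i)=B_i$, and $\iota=r$ on the negative ends;*

*(b) $(U,\mu)$ is a Weinstein cobordism with the given negative ends, and one of its sublevel sets $\nu$ is a regular neighborhood of $A$ and those ends.*

*Proof.* **The involution.** Pair the points of $A_i\cap B_l$ with those of $A_l\cap B_i$, respecting signs. For $i=l$, pair the positive points in twos, and pair each negative point with itself.

At each crossing take Darboux coordinates $(q,p)\in\mathbb R^2\times\mathbb R^2$ with $A=\{p=0\}$ and $B=\{q=0\}$. Map the chart at a crossing to the chart at its partner by
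$$(q,p)\mapsto(p^\perp,-q^\perp),$$
where $\perp$ is rotation by $\pi/2$. This formula defines a symplectic involution.

We can choose the charts so that it carries the orientations of $A$ and $B$ to each other. For two distinct crossings of equal sign, reverse $(q_1,p_1)$ in one chart if necessary. For a crossing paired with itself, the condition is that the crossing be negative, because $(q_1,q_2,p_1,p_2)$ is a negative coordinate system.

We now have orientation-preserving germs of maps $A_i\to B_i$ at the crossings, and the germ $r$ at the end. Extend them to a diffeomorphism $h\colon A\to B$.

Choose cotangent neighborhoods of $A$ and $B$ agreeing with the Darboux charts. At the ends of $A$, use the symplectization of a standard neighborhood of $\Lambda_0$. This is a neighborhood in $T^*(\mathbb R_t\times S^1)$ with Liouville field $y\partial_y+\partial_t$, where $y$ is the fiber coordinate. At the ends of $B$, use its image under $r$. The cotangent lifts of $h$ and $h^{-1}$, the maps at the crossings, and $r$ now fit together into a germ of a symplectic involution $\iota$.

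**The Liouville field.** Give $A\setminus B$ a metric $g$ with cylindrical ends. It is a product at the ends of $A$, and is $|dq|^2/|q|^2$ near the crossings.

Choose a Morse function $f$ on $A$ which equals $t$ at the ends and $|q|^2$ near the crossings, and whose other critical values lie in $(1,2)$. Choose a gradient-like field $V_0$ for $f$, equal to $\partial_t$ at the ends and to $\frac12q\partial_q$ near the crossings. It is a Killing field on all the cylinders.

Let $V=\rho V_0$, where the positive function $\rho$ is a small constant on a large compact set and rises slowly to $1$ along the cylinders. Then $\mathcal L_Vg$ is as small as we like, and we arrange that $\mathcal L_Vg\le g$.

On $T^*A$, let $\zeta$ be the sum of $y\partial_y$ and the cotangent lift of $V$. Transport $\zeta$ to $T^*B$ by $\iota$. Near a crossing both definitions give $\frac12(q\partial_q+p\partial_p)$, and far down the ends both give the standard Liouville field. So $\zeta$ is an $\iota$-invariant Liouville field near $A\cup B$ and the ends. Let $\mu$ be its dual form.

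**The boundary.** Put $\Psi=|y|_g^2$ on $T^*(A\setminus B)$, and transport it by $\iota$. Near a crossing both definitions give $|q|^2|p|^2$. On each end, extend $\Psi$ as $e^{2t}\psi$, where $\psi\geq0$ is an $r$-invariant function on $S$ vanishing exactly on $\Lambda_0\cup r(\Lambda_0)$.

Then $\Psi$ is $\iota$-invariant and vanishes exactly on $A\cup B$. The bound on $\mathcal L_Vg$ gives $\zeta\Psi\ge\Psi$. For small $\delta$, the set $U=\{\Psi\le\delta\}$ is therefore invariant, and has compact boundary along which $\zeta$ points outward. This proves (a).

**The Morse function.** All zeros of $\zeta$ lie on $A\cup B$. Choose an increasing diffeomorphism $u$ of $\mathbb R$ which is the identity on $(-\infty,\frac12]$ and has $u(1)>2$. Define $\phi$ to be $f$ on $A$ and $u\circ f\circ\iota$ on $B$. Extend it as $t$ on the ends, as $|q|^2+|p|^2$ near the crossings, by adding $|y|^2$ near the other zeros, and arbitrarily elsewhere.

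The field $\zeta$ is gradient-like for $\phi$ near its zeros and on the ends. We have $d\phi(\zeta)>0$ on the remaining compact part of $A\cup B$. So $\zeta$ is gradient-like on all of $U$ once $\delta$ is small. Increase $\phi$ along the flow in a collar, to make $\partial U$ its top level set.

The critical points in $\nu=\{\phi\le2\}$ are exactly those on $A$. The cores of the corresponding handles form a handle decomposition of $A$ relative to its ends. So $\nu$ is a regular neighborhood of $A$ and the ends, which proves (b). ∎

*Proof of Theorem 1.3.* Shrink the domain of $j$ until its image lies in the interior of $\nu$. Let $P$ be the result of surgery on $j$ inside $U$. It is a connected Liouville domain, with a primitive equal to $\mu$ outside the image of $j$. Let $\tau=\iota|_{\partial U}$. This is an involution preserving the contact form.

*The domain is Stein.* It is the union of the surgered manifold $\nu_j$ and the Weinstein cobordism $U\setminus\operatorname{int}\nu$. Each component of $\nu_j$ is a Liouville filling of $S^1\times S^2$. The contact structure filled is tight, hence standard. By [We], a minimal strong filling of it is deformation equivalent to $Q$. Since $H^2(Q,\partial Q;\mathbb R)=0$, the deformation is through Liouville domains. So $\nu_j$ is Stein, and hence so is $P$.

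*The twist is $W'$.* We have $Z_j=(Z\setminus\operatorname{int}U)\cup P$. The map $\iota$ identifies $P$ with the result of surgery on the system $\iota j$ inside $U$. Therefore
$$Z_{\iota j}=(Z\setminus\operatorname{int}U)\cup_\tau P=(Z_j)_\tau .$$
The systems $\iota j$ and $j'$ have the same planes, and both equal $r$ on the ends. By Lemma 4.2(b),
$$(\widehat W)_\tau\cong Z_{\iota j}\cong Z_{j'}\cong\widehat W' .$$
Finally, conjugate by the Liouville flows of $\widehat W$ and $\widehat W'$. This moves a rescaled copy of $P$ into the interior of $W$, and makes the isomorphism the identity near $\partial W$ and outside $W$. ∎

## 6 Proof of the main result

Assume that $X$ and $X'$ satisfy condition (3) of Theorem 1.1. Fix a compatible almost complex structure $J$ on $X$, with metric $g$, and likewise on $X'$. Constants $c,C,\eta$ are positive and independent of the large integer $k$. Norms are taken in the metric $kg$ unless we say otherwise.

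**Lemma 6.1.** *There is an integer $d$ with the following property. For all large $k$ there are weights $a_0,\dots,a_d\ge c$ with sum $1$, Hermitian line bundles $L_i\to X$ with curvature $-2\pi\sqrt{-1}\,\omega_i$, and sections $s_i$ of $L_i$, such that:*

*(a) $\sum a_i\omega_i=k\omega$, and $\omega_i-k\omega$ is bounded, with all derivatives, in the metric $g$;*

*(b) $|s_i|+|\nabla s_i|\le C$ and $|\bar\partial s_i|+|\nabla\bar\partial s_i|\le Ck^{-1/2}$;*

*(c) for each set $I$ of indices, wherever $s_I=(s_i)_{i\in I}$ has norm at most $\eta$, the map $\nabla s_I$ has a right inverse of norm at most $1/\eta$.*

*Such data also exist on $X'$, with the same weights and the same numbers $c_1(L_i)\cdot c_1(L_l)$ and $c_1(X)\cdot c_1(L_i)$.*

*Proof.* Let $v_1,\dots,v_d$ be a basis of the subgroup of $\mathbb R$ generated by the periods of $\omega$ and $\omega'$. Then $[\omega]=\sum v_\alpha h_\alpha$ and $[\omega']=\sum v_\alpha h'_\alpha$, with $h_\alpha$ and $h'_\alpha$ integral. The $v_\alpha$ are independent over $\mathbb Q$, and so are the $v_\alpha\otimes v_\beta$. Equality of $\Delta$ and of $c_1\cdot[\omega]$ therefore means
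$$h_\alpha\cdot h_\beta=h'_\alpha\cdot h'_\beta,\qquad c_1(X)\cdot h_\alpha=c_1(X')\cdot h'_\alpha .$$

Represent $h_\alpha$ by closed forms $\beta_\alpha$ with $\sum v_\alpha\beta_\alpha=\omega$. In $\mathbb Z^d$ put
$$n_0=\lfloor kv\rfloor-(1,\dots,1),\qquad n_i=n_0+3d\,e_i\quad(1\le i\le d).$$
These points are at bounded distance from $kv$, and $kv=\sum a_in_i$ with $\sum a_i=1$ and $a_i\ge1/(3d)$. Set $\omega_i=\sum_\alpha (n_i)_\alpha\beta_\alpha$, and use the same $n_i$ on $X'$. This gives (a) and the last assertion.

We now use [A1, Theorem 1.1], applied to the zero section. For a sum of line bundles with curvatures as in (a), it says the following. A sequence of asymptotically holomorphic sections has an arbitrarily $C^1$-small asymptotically holomorphic perturbation which, for large $k$, is transverse to zero in the uniform sense of (c). Asymptotically holomorphic sections satisfy (b).

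Apply this to $\bigoplus_{i\in I}L_i$ for each $I$ in turn. Take each perturbation small enough to retain the transversality already achieved. ∎

For large $k$, the zero sets $D_i$ are symplectic surfaces. They meet transversely and positively, with no triple points. Let $D=\bigcup D_i$. On $X\setminus D$ define a function $\phi$ and a real 1-form $\lambda$ by
$$\phi=-\frac1{2\pi}\sum a_i\log|s_i|,\qquad \Theta=-\frac1{2\pi}\sum a_i\frac{\nabla s_i}{s_i}=d\phi+\sqrt{-1}\,\lambda .$$
Then $\phi$ is exhausting and $d\lambda=k\omega$.

We will use one computation twice. Suppose that $\lambda_*=-d\phi\circ J+e$, that $d\lambda_*$ tames $J$, and that $\zeta$ is the Liouville field of $\lambda_*$. Evaluating $\lambda_*$ on $J\zeta$ gives
$$d\phi(\zeta)=d\lambda_*(\zeta,J\zeta)-e(J\zeta). \tag{6.1}$$

**Lemma 6.2.** *For large $k$, and then large $R$, the domain $W=\{\phi\le R\}$ with the form $\lambda$ is Stein. Each $D_i$ is connected.*

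*Proof.* Let $m=\min_i|s_i|$. At a given point, apply (c) to the set of indices with $|s_i|\le\eta/(d+1)$. If this set is nonempty, we get a vector of bounded length on which the derivative of the smallest section has norm $1$, and the derivatives of the other sections in the set vanish. Hence, in all cases,
$$|\Theta|\ge c/m-C,\qquad |\Theta^{0,1}|\le Ck^{-1/2}/m .$$

Put $e=\lambda+d\phi\circ J$, which is a constant linear expression in $\Theta^{0,1}$. Fix a small $\delta$ independent of $k$. For large $k$:

* on $\{m\le3\delta\}$, we have $d\phi\neq0$ and $|e|\le Ck^{-1/2}|d\phi|$;
* on $\{m\ge\delta\}$, we have $|e|+|\nabla e|\le Ck^{-1/2}$, by (b).

Take a cutoff $\kappa$ with $|d\kappa|\le C$, equal to $0$ on $\{m\le\delta\}$ and to $1$ on $\{m\ge2\delta\}$. The forms $\lambda_t=\lambda-t\kappa e$ have differentials taming $J$, and they agree with $\lambda$ near $D$.

On $\{m\ge2\delta\}$ we have $\lambda_1=-d\phi\circ J$ exactly. Elsewhere the error is at most $Ck^{-1/2}|d\phi|$. So (6.1) gives $d\phi(\zeta)\ge c(|\zeta|^2+|d\phi|^2)$ for the Liouville field $\zeta$ of $\lambda_1$.

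The critical points of $\phi$ lie in $\{m>3\delta\}$. Perturb $\phi$ there to a Morse function, keeping $\lambda_1=-d\phi\circ J$. The result is a Weinstein structure homotopic to $\lambda$.

The same argument applies to the single section $s_i$ and the form $\omega_i$. A connected Weinstein 4-manifold has connected boundary, so $D_i$ is connected. ∎

Fix one large $k$ for both manifolds, and rename $k\omega$ and $k\omega'$ as $\omega$ and $\omega'$. Write $X=\mathcal C\cup W$, where $\mathcal C=D\cup\{\phi\ge R\}$, and let $Y=\partial W$.

**Lemma 6.3 (A common concave piece).** *For large $R$ there is a connected Stein filling $W'$ of $Y$ such that $\mathcal C\cup W'$ is symplectomorphic to $X'$.*

*Proof.* By Lemma 6.1, connectedness and adjunction, $D$ and $D'$ have the same genera, self-intersections and numbers of nodes.

Near a node of $D_i\cap D_l$, choose unitary trivializations of $L_i$ and $L_l$, and use $(s_i,s_l)$ as coordinates. By (b) and (c), the standard complex structure in these coordinates is close to $J$ at the node, so it is tame. Do the same on $X'$.

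Choose orientation-preserving diffeomorphisms $D_i\to D_i'$, covered by unitary isomorphisms $L_i|_{D_i}\to L'_i|_{D'_i}$, which are the identity in the charts at the nodes. Give each $D_i$ a complex structure which is standard in those charts, and transport it to $D_i'$.

Along $D_i$ there is an exact sequence
$$0\to TD_i\to TX\xrightarrow{\nabla s_i}L_i\to0 .$$
The tame complex structures on $TX$ making this sequence complex linear form a convex set. It is nonempty, by the symplectic orthogonal splitting. Choose such structures, standard near the nodes, along both $D$ and $D'$.

Choose complex linear isomorphisms between the two exact sequences, again standard near the nodes. By the tubular neighborhood theorem, they are the derivative of a diffeomorphism $\Phi$ between neighborhoods of $D$ and $D'$ which is the identity in the node charts.

Extend the complex structure along $D$ to an almost complex structure $J_1$ nearby. Both $\omega$ and $\Phi^*\omega'$ tame $J_1$ near $D$. So the forms
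$$\lambda_t=(1-t)\lambda+t\Phi^*\lambda',\qquad\omega_t=(1-t)\omega+t\Phi^*\omega'$$
are a family of primitives and symplectic forms there.

The form $\bar\partial_{J_1}s_i$ vanishes along $D_i$, so $\bar\partial_{J_1}s_i/s_i$ is bounded. Extend the bundle isomorphisms to neighborhoods. The sections $s_i$ and $\Phi^*s'_i$ then agree to first order along $D_i$, so their logarithmic derivatives differ by a bounded form. It follows that $\lambda_t+d\phi\circ J_1$ is bounded near $D$, while $|d\phi|\to\infty$.

By (6.1), for large $R$ the Liouville field of every $\lambda_t$ increases $\phi$ on $\mathcal C\setminus D$. Thus each $(\mathcal C,\omega_t)$ has concave boundary. Also, $W'=X'\setminus\operatorname{int}\Phi(\mathcal C)$ is a Liouville domain for $\lambda'$ containing the whole skeleton of $X'\setminus D'$. It is Stein by Lemma 6.2.

Gray's theorem makes $W'$ a filling of each $(Y,\ker\lambda_t|_Y)$, smoothly in $t$. Gluing gives a smooth family of closed symplectic manifolds $X_t=(\mathcal C,\omega_t)\cup W'$, with $X_1=X'$.

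The form on $X_t$ has a primitive on the complement of $D$, whose integral around a shrinking meridian of $D_i$ tends to $-a_i$. By Stokes' theorem, the class of the form is $\sum a_i\,\mathrm{PD}[D_i]$ for every $t$. Moser's theorem now gives a symplectomorphism $X_0\to X_1$. ∎

*Proof of Theorem 1.1.* Condition (1) implies (2), and (2) implies (3) by Proposition 2.3.

Assume (3). After scaling both forms by $k$, Lemmas 6.2 and 6.3 give
$$X=\mathcal C\cup W,\qquad X'\cong\mathcal C\cup W',$$
where $W$ and $W'$ are connected Stein fillings of $Y$. The numbers $c_1^2$ and $c_2$ determine $\chi$ and $\sigma$. By additivity, $W$ and $W'$ have the same Euler characteristic and signature.

Theorem 1.3 supplies $P\subset W$ and $\tau$ with
$$X_\tau=\mathcal C\cup W_\tau\cong\mathcal C\cup W'\cong X' .$$
Dividing the forms by $k$ gives (1). ∎

## 7 Questions

**Question 7.1.** Is there a finite list of pairs $(P,\tau)$ whose twists, applied repeatedly, relate any two simply connected symplectic 4-manifolds with the same four invariants?

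**Question 7.2.** The least number of planes needed in Proposition 4.3 measures a distance between two fillings. Is it unbounded among simply connected fillings?

**Question 7.3.** Can $P$ be given an explicit Lefschetz fibration whose boundary open book is preserved by $\tau$? This is the analogue, for our domains, of the last question in [GK].

**Question 7.4.** Proposition 2.3 extends to every dimension $2m$, giving invariants $c_I\cdot[\omega]^{\otimes l}\in\mathbb R^{\otimes l}$ for $1\le l\le m$. What further invariants of twisting are there when $m\ge3$?
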